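\documentclass[12pt]{amsart}
\usepackage{fullpage,amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\newtheorem{Thm}{Theorem}[section]
\newtheorem{Lem}[Thm]{Lemma}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Coro}[Thm]{Corollary}
\theoremstyle{remark}
\newtheorem{Rem}[Thm]{Remark}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\eps}{\varepsilon}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\ind}[1]{\mathbf 1_{\{#1\}}}

\begin{document}
\title{The Anderson transition on hyperbolic lattices of large degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Absolutely continuous spectrum for the Anderson model is well understood on trees, where the branches at a vertex are independent. Here it is established on a class of non-amenable graphs with cycles, which contains the regular tessellations of the hyperbolic plane with large degree and large faces. The transition is located as well. For degree $K$, hopping $g/(K\log K)$ and single-site density $\rho$, the spectrum on these lattices is asymptotically purely absolutely continuous where $4g\rho>1$ and pure point where $4g\rho<1$. The second statement holds on every graph of maximal degree $K$. On $\Z^d$ it lowers Anderson's disorder threshold for complete localization from $2e\,d\log d$ to $4\,d\log d$. Both proofs decide which logarithmic layers of a product of heavy-tailed variables actually contribute.
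\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Localized and extended states on graphs}
The Anderson model \cite{And} is the operator $H=tA+V$, where $A$ is the adjacency operator of a graph, $t>0$, and $V$ is an i.i.d.\ potential. At which energies is its spectrum pure point, and at which is it absolutely continuous? Two kinds of answers are available.

The first concerns localization, and applies to general graphs. For small $t$ the spectrum is pure point \cite{FS,AM}. On $\Z^d$, with $V$ uniform on $[-1,1]$, Schenker \cite{Sch} proved this under the condition $1/t>e\mu_d\log(1/t)$, where $\mu_d\sim2d$ is the connective constant. This is the threshold proposed by Anderson in 1958.

The second concerns extended states on trees. Klein \cite{Kl} found absolutely continuous spectrum at weak disorder, and Aizenman and Warzel \cite{AW13} gave an essentially sharp criterion based on resonances. For degree $K$ and $t=g/(K\log K)$, the theory of Abou-Chacra, Anderson and Thouless \cite{AAT} places the transition near the energies $E$ with
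\begin{equation}\label{eq:edge}
4g\rho(E)=1,
\end{equation}
where $\rho$ is the density of the potential. On trees of large degree this was confirmed by Bapst \cite{Bap}, and in a refined form by Aggarwal and Lopatto \cite{AL}.

These proofs use that removing a vertex splits a tree into independent pieces. A hyperbolic lattice remains connected after any finite ball is removed. Numerical work shows a transition on such lattices \cite{CMB}, but we know of no proof of absolutely continuous spectrum on any of them. The contributions of this paper are as follows.
\begin{enumerate}[(i)]
\item We prove pure absolute continuity on unimodular transitive graphs of large degree, large girth and small adjacency norm. The required girth does not grow with the degree.
\item We prove localization up to the threshold \eqref{eq:edge} on all graphs of large maximal degree.
\item On hyperbolic lattices the two results match, so that \eqref{eq:edge} gives the asymptotic phase diagram.
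\end{enumerate}

The problem was suggested by an analogy with the work of Bai, Kulik and Wang \cite{BKW} on extremes of a double-stable process. There, the probability that a product of heavy-tailed factors is large is spread evenly over logarithmic layers. Some layers contribute to the expected number of exceedances but not to the macroscopic limit, and the proportion of remaining layers determines the extremal index. Their proof proceeds by de-aggregation, a two-moment argument and truncation.

Heuristically, a similar count explains \eqref{eq:edge}. A step through a site multiplies an amplitude by $t\Gamma$, where $\Gamma$ is a diagonal Green function and $\P(|\Gamma|>r)\approx2\rho(E)/r$. Summed over $K$ neighbors, the layers $|\Gamma|\approx t^{-a}$ have mean contribution $2g\rho(E)\,da$, uniformly in $a>0$. A site in a layer $a>2$ shifts the energy of the next site by $t^{2-a}\gg1$. Such layers enter Anderson's estimate, but they do not propagate. The remaining interval has length $2$, which gives \eqref{eq:edge}.

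\begin{Rem}
Absolutely continuous spectrum is also known on Bethe strips \cite{KS}, trees of finite cone type \cite{KLW} and certain antitrees \cite{Sad}, all of which admit exact recursions. A criterion for resonant delocalization on general graphs is given in \cite{AW16}. We take from \cite{AW13} the idea of showing that resonances push up a quantile of $\im G$. The linear inequality \eqref{eq:linear} below is a form of the stability analysis of \cite{AAT}.
\end{Rem}

\subsection{The model}
Let $\GG$ be a countable simple graph with degrees at most $K$. Let $(V_x)$ be i.i.d.\ with a density satisfying
\begin{equation}\label{eq:rho}
\rho(v)\le\frac{C_\rho}{1+v^2},\qquad v\in\R.
\end{equation}
The uniform, Gaussian and Cauchy laws qualify. We fix $\rho$, a number $g>0$ and a compact interval $I$ of positive length, and set
\[
H=tA+V,\qquad G=(H-z)^{-1},\qquad z=E+i\eta,\qquad L=\log(1/t).
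\]
A transitive graph is \emph{unimodular} if the mass transport principle $\sum_yf(x,y)=\sum_yf(y,x)$ holds for all automorphism-invariant $f\ge0$. This is so for Cayley graphs, and whenever vertex stabilizers are finite. The \emph{hyperbolic lattice} $\{p,K\}$ is the graph of the tessellation by regular $p$-gons, $K$ of which meet at each vertex. The standard Cayley graph of the surface group of genus $n\ge2$ is $\{4n,4n\}$.

We record the usual resolvent identities. Let $M$ be $tA$ plus a diagonal operator whose imaginary part is negative and bounded away from zero, and let $G=M^{-1}$. A superscript indicates deleted vertices. Put $R_x(x)=1$ and
\[
\Sigma_x=t^2\sum_{y,y'\sim x}G^x(y,y'),\qquad R_x(w)=-t\sum_{y\sim x}G^x(y,w),\quad w\ne x.
\]
These do not depend on $M_{xx}$, and $\im\Sigma_x\ge0$. With $G^y(x,w)=0$ when $y\in\{x,w\}$,
\begin{gather}
G(x,w)=\frac{R_x(w)}{M_{xx}-\Sigma_x},\qquad G(x,w)=G^y(x,w)+G(x,y)R_y(w),\label{eq:one}\\
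\im G(y,y)=\sum_w|\im M_{ww}|\,|G(w,y)|^2.\label{eq:ward}
\end{gather}

\subsection{Main results}
The first result concerns extended states.

\begin{Thm}\label{thm:ac}
Let $b\in(0,1)$, and suppose that $\rho\ge\rho_-$ on a neighborhood of $I$, where
\[
4g(1-b)\rho_->1.
\]
There exist $K_0$ and $n_0$ with the following property. Let $\GG$ be a connected, unimodular transitive graph of degree $K\ge K_0$ and girth at least $n_0$, with $\|A\|\le K^{(1+b)/2}$, and let $t=g/(K\log K)$. Then almost surely $I$ is contained in the spectrum of $H$, and the spectrum in $I$ is purely absolutely continuous. The number $n_0$ depends only on $b$ and $g\rho_-$.
\end{Thm}

The second result needs no geometric assumption.

\begin{Thm}\label{thm:pp}
Suppose that $\rho\le\rho_+$ on a neighborhood of $I$, where $4g\rho_+<1$. There exists $K_0$ such that for $K\ge K_0$, every graph with degrees at most $K$, and $0<t\le g/(K\log K)$, there are $s\in(0,1)$ and $\mu>0$ with
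\begin{equation}\label{eq:fm}
\sup_{E\in I,\,0<\eta\le1}\ \sup_x\ \sum_we^{\mu\operatorname{dist}(x,w)}\,\E|G(x,w)|^s<\infty.
\end{equation}
In particular, the spectrum of $H$ in $I$ is almost surely pure point.
\end{Thm}

\subsection{Comments}
First, the two theorems meet on hyperbolic lattices.

\begin{Coro}\label{coro:hyp}
Let $\rho$ be continuous, and let $I_1\subset\{4g\rho>1\}$ and $I_2\subset\{4g\rho<1\}$ be compact intervals. For all large enough $p$ and $K$, the Anderson model on $\{p,K\}$ with $t=g/(K\log K)$ almost surely has purely absolutely continuous spectrum filling $I_1$, and only pure point spectrum in $I_2$.
\end{Coro}

\begin{proof}
The lattice is transitive with finite stabilizers and has girth $p$. Every finite planar graph has an orientation with out-degrees at most $3$, so the Schur test gives $\|A\|\le2\sqrt{3K}$. Hence Theorem \ref{thm:ac} applies with $b$ arbitrarily small. Theorem \ref{thm:pp} gives the rest.
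\end{proof}

For the standard Cauchy law and $g>\pi/4$, for example, the spectrum is $\R$, both phases occur, and the transition takes place near $\pm\sqrt{4g/\pi-1}$.

Second, Theorem \ref{thm:pp} with $K=2d$, $\rho_+=1/2$ and $I=[-2,2]$ improves the constant $2e$ of \cite{And,Sch}.

\begin{Coro}
Let $V$ be uniform on $[-1,1]$ and $\eps>0$. For $d$ large enough and $1/t\ge(4+\eps)\,d\log d$, the whole spectrum of $H$ on $\Z^d$ is almost surely pure point.
\end{Coro}

By Theorem \ref{thm:ac}, the constant in Theorem \ref{thm:pp} cannot be improved in the class of all graphs.

Third, the results are asymptotic. For a fixed lattice they leave a small window around \eqref{eq:edge} undecided. They do not cover tessellations of small degree, and they give no extended states on $\Z^d$.

\emph{Organization and notation.} Theorems \ref{thm:ac} and \ref{thm:pp} are proved in Sections \ref{sec:ac} and \ref{sec:pp}. The spectral theory that we quote is stated in Appendix \ref{sec:back}, and three auxiliary estimates are proved in Appendix \ref{sec:est}. Throughout, $E\in I$, $0<\eta\le1$, and $K$ is large; in particular $t\le1/K$. The constants $C,c>0$ and all $o(1)$ terms, which refer to $K\to\infty$, are uniform in $z$ and in the graph.

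\section{Absolutely continuous spectrum}\label{sec:ac}

Here $t=g/(K\log K)$, so that $KtL\to g$. Choose $\beta\in(b,1)$, $\eps\in(0,1/12)$ and an integer $D\ge2$ such that
\begin{equation}\label{eq:param}
\lambda_\infty:=4g\rho_-(1-\beta)(1-8\eps)\quad\text{satisfies}\quad\lambda_\infty\frac{\sin(\pi/D)}{\pi/D}>1.
\end{equation}
Choose $\delta\in(0,1)$ such that $\rho\ge\rho_-$ within distance $3\delta$ of $I$. Set
\[
\ell=\max(10,D+1),\qquad\kappa=t^\ell,\qquad c_0=\frac{\eps}{8\|\rho\|_\infty}.
\]

\subsection{A local representation}
Fix a vertex $x$. For $k=1,2$ let $N_k$ be the sphere of radius $k$ around $x$, and $B_k$ the ball of radius $k-1$. If the girth exceeds $6$, the Schur complement formula gives
\[
G^{B_k}\big|_{N_k}=(V-z-S)^{-1},\qquad S_{yy'}=t^2\sum_{\substack{w\sim y,\ w'\sim y'\\ w,w'\notin B_k\cup N_k}}G^{B_k\cup N_k}(w,w').
\]
The matrix $S$ is symmetric, $\im S$ is positive semidefinite, and $S$ is measurable with respect to the $\sigma$-field $\mathcal F_k$ of the potentials outside $B_k\cup N_k$. Put $d_y=V_y-z-S_{yy}$ for $y\in N_k$. Given $\mathcal F_k$, the $d_y$ are independent and
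\begin{equation}\label{eq:small}
\P(|\re d_y|\le r\mid\mathcal F_k)\le2\|\rho\|_\infty r.
\end{equation}
Define
\[
\mathcal E_k=\big\{|S_{yy'}|\le\kappa^{20}\text{ and }\kappa^2\le|d_y|\le\kappa^{-2}\text{ for all distinct }y,y'\in N_k\big\}.
\]

\begin{Lem}\label{lem:loops}
There exists $n_0=n_0(\ell,b)$ such that $\P(\mathcal E_k^c)\le\kappa$, $k=1,2$, if the girth is at least $n_0$.
\end{Lem}

\begin{proof}
Fix $s<1$ larger than $3/4$ and $(1+b)/2$. In Lemma \ref{lem:AM} we then have $q\le K^{-c}$, with $c>0$ depending only on $b$. For $y\ne y'$, a path from $w$ to $w'$ outside $B_k\cup N_k$ closes up to a cycle with at most six more edges. Hence
\[
\P\Big(\max_{y\ne y'}|S_{yy'}|>\kappa^{20}\Big)\le CK^6q^{n_0-6}\kappa^{-20}=o(\kappa)
\]
for $n_0$ large. The same lemma gives $\E|S_{yy}|^s\le CK^2$. With \eqref{eq:rho} and \eqref{eq:small}, the condition on the $d_y$ therefore fails with probability at most $CK^2\kappa^2+CK^4\kappa^{3/2}=o(\kappa)$.
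\end{proof}

On $\mathcal E_k$, every principal submatrix $M$ of $V-z-S$ is close to its diagonal part $\Delta$. In the maximal row sum norm, $\|\Delta^{-1}\|\le\kappa^{-2}$ and $\|M-\Delta\|\le\kappa^{19}$, so
\begin{equation}\label{eq:neumann}
\|M^{-1}\|\le2\kappa^{-2},\qquad\|M^{-1}-\Delta^{-1}\|\le2\kappa^{15}.
\end{equation}

From now on $S$ refers to $k=1$, and $N=N_1$, $\mathcal F=\mathcal F_1$. Let $\chi_y\in\R^N$, $y\in N$, be the columns of $(\eta+\im S)^{1/2}$. They are $\mathcal F$-measurable, and $\im d_y=-\|\chi_y\|^2$. Put
\[
X_y=\frac{t\chi_y}{d_y},\qquad m=\max_{y\in N}\|\chi_y\|.
\]
For adjacent vertices $w,w'$ write $Y_w^{w'}=(\eta+\im\Sigma_w^{w'})^{1/2}$. Call $y\in N$ \emph{tunable} if $|S_{yy}|\le2\delta$. Let $\mathcal O\in\mathcal F$ be the event that at most $\eps K$ vertices of $N$ are not tunable.

\begin{Lem}\label{lem:local}
We have $\P(\mathcal O^c)\le2\kappa$. On $\mathcal E_1$, for every $y\in N$,
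\begin{align}
|\Sigma_y^x-S_{yy}|&\le\kappa,& Y_y^x&\le\|\chi_y\|+\kappa^{17}m,\label{eq:in}\\
|\Sigma_x^y|&\le t^2\sum_{y'\in N}|d_{y'}|^{-1}+\kappa,& Y_x^y&\ge\Big\|\sum_{y'\ne y}X_{y'}\Big\|-\kappa^{14}m.\label{eq:out}
\end{align}
\end{Lem}

\begin{proof}
Let $M$ be the restriction of $V-z-S$ to $N\setminus\{y\}$, and let $f=M^{-1}(S_{y'y})_{y'\ne y}$. Taking one more Schur complement gives
\[
\Sigma_y^x=S_{yy}+\sum_{y'\ne y}S_{yy'}f_{y'},\qquad Y_y^x=\Big\|\chi_y+\sum_{y'\ne y}f_{y'}\chi_{y'}\Big\|.
\]
By \eqref{eq:neumann}, $|f_{y'}|\le2\kappa^{18}$, and \eqref{eq:in} follows. Next let $\gamma=M^{-1}\mathbf 1$. Then
\[
\Sigma_x^y=t^2\sum_{y'\ne y}\gamma_{y'},\qquad\im\Sigma_x^y=t^2\Big\|\sum_{y'\ne y}\gamma_{y'}\chi_{y'}\Big\|^2,
\]
and $|\gamma_{y'}-1/d_{y'}|\le2\kappa^{15}$. This gives \eqref{eq:out}.

On $\mathcal E_2$, \eqref{eq:neumann} gives $|S_{yy}|\le t^2\sum_{w\in N_2,\,w\sim y}|d_w|^{-1}+\kappa$. So $y$ is tunable unless one of these $w$ has $|d_w|<KLt^2$. Given $\mathcal F_2$, the latter events are independent for different $y$, and by \eqref{eq:small} each has probability $O(K^2Lt^2)=O(1/L)$. Hoeffding's inequality yields $\P(\mathcal O^c)\le\kappa+e^{-cK}$.
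\end{proof}

\subsection{Overview of the proof}
For a vertex $w$ and a neighbor $w'$, put
\[
U_w^{w'}=Y_w^{w'}\ind{|\Sigma_w^{w'}|\le\delta}.
\]
Let $U_w$ be the largest $u$ such that $U_w^{w'}\ge u$ for at least $(1-3\eps)K$ neighbors $w'$. By transitivity $\overline F(u):=\P(U_w>u)$ does not depend on $w$. Our goal is to bound a quantile of $U_w$ from below, uniformly in $\eta$.

We use the layers $a\in[\beta,2-\beta]$, through the weight
\[
\omega(r)=\big(r\wedge t^\beta-t^{2-\beta}\big)_+=\int_{t^{2-\beta}}^{t^\beta}\ind{r>r'}\,dr'.
\]
For $u>0$ define
\[
Z=\sum_{y\in N}\omega(tU_y/u)\ind{U_y^x\ge U_y},\qquad
\Psi(u)=K\,\E\,\omega(tU_x/u)=K\int_{t^{2-\beta}}^{t^\beta}\overline F(ru/t)\,dr.
\]
There are three steps.
\begin{enumerate}[(i)]
\item (De-aggregation) One resonant neighbor is enough to make $U_x$ large. This bounds $\overline F$ from below in terms of $Z$ (Proposition \ref{prop:deagg}).
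\item (Two-moment estimate) The terms of $Z$ are dependent, but the bound on $\|A\|$ prevents clustering in the chosen layers. So $Z$ can be replaced by $\Psi$ (Proposition \ref{prop:two}).
\item (Summation over layers) The resulting inequality for $\overline F$ has no solution whose quantiles are too small (Proposition \ref{prop:layers}).
\end{enumerate}

\subsection{De-aggregation}

\begin{Prop}\label{prop:deagg}
For $0<u\le\kappa^{20}$,
\[
\overline F((1-2\eps)u)\ge2\rho_-(1-\eps)\,\E(Z\wedge c_0)-2\kappa.
\]
\end{Prop}

\begin{proof}
For $v>0$ let $Z^*(v)=\sum_{y\text{ tunable}}\omega(t\|\chi_y\|/v)$. Define the $\mathcal F$-measurable variable
\[
Z^\circ=\begin{cases}c_0&\text{if }m>\kappa^{-10}u,\\ Z^*((1-\eps)u)\wedge c_0&\text{if }m\le\kappa^{-10}u.\end{cases}
\]
On $\mathcal E_1$ we have $Z\wedge c_0\le Z^\circ$. To see this in the second case, suppose that $\omega(tU_y^x/u)>0$. Then $U_y^x>tu$, and \eqref{eq:in} shows that $y$ is tunable and $\|\chi_y\|\ge(1-\eps)U_y^x$.

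We shall prove that on $\mathcal O$,
\begin{equation}\label{eq:cond}
\P\big(\{U_x>(1-2\eps)u\}\cup\mathcal E_1^c\mid\mathcal F\big)\ge2\rho_-(1-\eps)Z^\circ.
\end{equation}
Taking expectations then gives the proposition, because $\P(\mathcal E_1^c)\le\kappa$, $\P(\mathcal O^c)\le2\kappa$ and $6\rho_-c_0\le1$. All probabilities below are conditional on $\mathcal F$.

\emph{Case 1: $m>\kappa^{-10}u$.} Choose $y_*$ with $\|\chi_{y_*}\|=m$, and fix $y\ne y_*$. Suppose that
\[
\Big\|\sum_{y'\ne y}X_{y'}\Big\|\le\kappa^8m\quad\text{and}\quad|d_{y_*}|\le\kappa^{-2}.
\]
Projecting on $\chi_{y_*}$ gives $|1/d_{y_*}-\zeta|\le\kappa^7$, where $\zeta$ does not depend on $V_{y_*}$. This confines $V_{y_*}$ to a set of diameter at most $2\kappa^3$. The probability that it happens for some $y\neq y_*$ is thus $O(K\kappa^3)$. Also, all $|d_y|$ are at least $KLt^2$ with probability $1-O(1/L)$.

Outside these exceptional events, \eqref{eq:out} shows that on $\mathcal E_1$ we have $U_x^y\ge(\kappa^8-\kappa^{14})m>u$ for every $y\ne y_*$. So the left side of \eqref{eq:cond} is $1-o(1)$, while the right side is at most $\eps/4$.

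\emph{Case 2: $m\le\kappa^{-10}u$.} In particular $m\le\kappa^{10}$. The function $Z^*$ is continuous and decreases to zero. Let $v$ be the smallest number with $v\ge(1-\eps)u$ and $Z^*(v)=Z^\circ$. Set
\[
r_y=t\|\chi_y\|/v,\qquad\bar r_y=r_y\wedge t^\beta,\qquad\mathcal Y=\{y\text{ tunable}:r_y>t^{2-\beta}\}.
\]
For $y\in\mathcal Y$ let $J_y$ be the event $\{t^{2-\beta}\le|\re d_y|\le2\bar r_y\}$. Let $\mathcal Q_y$ be the event that
\begin{enumerate}[(a)]
\item $J_{y'}$ fails for all $y'\in\mathcal Y\setminus\{y\}$;
\item $|d_{y'}|\ge KLt^2$ for all $y'\ne y$;
\item $|d_{y'}|<t^{\beta/2}$ for at most $\eps K$ vertices $y'\ne y$.
\end{enumerate}
By \eqref{eq:small}, (a) fails with probability at most $4\|\rho\|_\infty(c_0+Kt^{2-\beta})=\eps/2+o(1)$. Conditions (b) and (c) fail with probability $o(1)$, the latter by Markov's inequality. Hence $\P(\mathcal Q_y)\ge1-\eps$. The event $\mathcal Q_y$ does not involve $V_y$, and the events $J_y\cap\mathcal Q_y$ are disjoint.

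Fix $y\in\mathcal Y$, condition also on $(V_{y'})_{y'\in N\setminus\{y\}}$, and put
\[
\nu=\re d_y,\qquad\alpha=\frac1{v\|\chi_y\|}\re\Big\langle\chi_y,\sum_{y'\ne y}X_{y'}\Big\rangle.
\]
Whatever $\alpha$ is, the set of $\nu$ with $0<|\nu|\le2\bar r_y$ and $|\alpha+r_y/\nu|\ge1$ has length at least $2\bar r_y$. Indeed, by symmetry let $\alpha\ge0$. If $\alpha\ge1/2$, the set contains $(0,2\bar r_y]$. If $\alpha<1/2$, it contains $[-\bar r_y/(1+\alpha),\bar r_y/(1-\alpha)]\setminus\{0\}$.

Removing $|\nu|<t^{2-\beta}$ leaves length at least $2\omega(r_y)$. As $y$ is tunable, the corresponding values of $V_y$ lie within $3\delta$ of $E$. Therefore the event $J_y'=J_y\cap\{|\alpha+r_y/\nu|\ge1\}$ has probability at least $2\rho_-\omega(r_y)$, and
\begin{equation}\label{eq:union}
\P\Big(\bigcup_{y\in\mathcal Y}J_y'\cap\mathcal Q_y\Big)\ge2\rho_-(1-\eps)Z^\circ.
\end{equation}

It remains to show that $U_x>(1-2\eps)u$ on $J_y'\cap\mathcal Q_y\cap\mathcal E_1\cap\mathcal O$. There,
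\[
r_y|1/d_y-1/\nu|\le r_ym^2\nu^{-2}\le2\kappa^{10}t^{-3}=o(1),
\]
so projecting on $\chi_y$ gives $\|\sum_{y'\in N}X_{y'}\|\ge(1-o(1))v$.

Since $Z^*(v)\le c_0$, at most $2c_0t^{-\beta}=o(K)$ tunable vertices have $r_{y'}>t^\beta$. Together with $\mathcal O$ and (c), this shows that all but at most $3\eps K$ vertices $y'\in N$ satisfy $\|X_{y'}\|=vr_{y'}/|d_{y'}|\le t^{\beta/2}v$. For these vertices, \eqref{eq:out} gives
\[
Y_x^{y'}\ge(1-o(1))v>(1-2\eps)u,\qquad|\Sigma_x^{y'}|\le1/L+t^\beta+\kappa\le\delta.
\]
Thus \eqref{eq:union} implies \eqref{eq:cond}.
\end{proof}

\subsection{The two-moment estimate}

\begin{Prop}\label{prop:two}
For every $u>0$, we have $\E(Z\wedge c_0)\ge(1-5\eps)\big(\Psi(u)\wedge\eps c_0\big)$.
\end{Prop}

\begin{proof}
Write $\Psi=\Psi(u)$, and assume $\Psi>0$. Each $y$ has at least $(1-3\eps)K$ neighbors $w$ with $U_y^w\ge U_y$. Mass transport therefore gives $\E Z\ge(1-3\eps)\Psi$. Next, $Z\le\sum_{y\sim x}\omega(tU_y/u)$ and $\omega\le t^\beta$. By Lemma \ref{lem:fiid},
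\[
\E Z^2\le\Psi^2+\|A\|^2t^\beta\Psi/K\le\Psi^2+K^{b-\beta}\Psi.
\]
Let $\mu=1\wedge(\eps c_0/\Psi)$. Since $Z\wedge c_0\ge\mu Z-\mu^2Z^2/c_0$ and $\beta>b$,
\[
\E(Z\wedge c_0)\ge\mu\Psi\big(1-3\eps-\eps-K^{b-\beta}/c_0\big)\ge(1-5\eps)\mu\Psi.\qedhere
\]
\end{proof}

\subsection{Summation over layers}
Let $p_*=\rho_-\eps c_0/2$.

\begin{Prop}\label{prop:layers}
For all $E\in I$ and $\eta\in(0,1]$, we have $\P(U_x>\kappa^{21}/2)\ge p_*$.
\end{Prop}

\begin{proof}
Let $u_*=\sup\{u:\overline F(u)\ge p_*\}$. By \eqref{eq:small} and \eqref{eq:out}, with probability $1-o(1)$ all $|\Sigma_x^y|$ are at most $\delta$, and then $U_x\ge\sqrt\eta$. So $u_*>0$. Suppose, for a contradiction, that $u_*<\kappa^{21}$.

For $0<h\le DL$ the level $u=u_*e^h/(1-2\eps)$ is at most $\kappa^{20}$, because $\ell\ge D+1$. Propositions \ref{prop:deagg} and \ref{prop:two} give
\[
p_*>\overline F(u_*e^h)\ge2\rho_-(1-6\eps)\big(\Psi(u)\wedge\eps c_0\big)-2\kappa.
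\]
By the choice of $p_*$, the minimum must equal $\Psi(u)$. Put $\phi(h)=e^h\overline F(u_*e^h)$ for $h\in\R$, and $T=(1-\beta)L-1$. Substituting $r=(1-2\eps)te^k$ in the integral defining $\Psi$, we obtain
\begin{equation}\label{eq:linear}
\phi(h)\ge\frac\lambda{2T}\int_{-T}^T\phi(h+k)\,dk-2\kappa e^h,\qquad0<h\le DL,
\end{equation}
where $\lambda=4\rho_-(1-8\eps)KtT\to\lambda_\infty$.

Let $j(h)=\sin(\pi h/(DL))$ on $[0,DL]$, and $j=0$ elsewhere. On $[-T,DL+T]$ the function $j$ dominates this sine. Hence, for all $h\in\R$,
\[
\frac1{2T}\int_{-T}^Tj(h+k)\,dk\ge\frac{\sin(\pi/D)}{\pi/D}\,j(h).
\]
Multiply \eqref{eq:linear} by $j$ and integrate. By \eqref{eq:param},
\[
\int\phi j\ge(1+c)\int\phi j-2\kappa t^{-D},\qquad\text{so}\qquad\int\phi j\le Ct.
\]
On the other hand, $\phi(h)\ge p_*e^h$ for $h<0$. Then \eqref{eq:linear} gives $\phi\ge c/L$ on $[1,2]$, and so $\int\phi j\ge c/L^2$. For large $K$ the two bounds are incompatible.
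\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ac}]
We use the facts (A1)--(A4) of Appendix \ref{sec:back}. For $\eta\le\kappa^{43}$, Proposition \ref{prop:layers} shows that with probability at least $p_*$ some $y\sim x$ satisfies
\[
\im\Sigma_x^y\ge\kappa^{43}\quad\text{and}\quad|\Sigma_x^y|\le\delta.
\]
For almost every $E$, the limits as $\eta\downarrow0$ exist almost surely, and these closed conditions pass to the limit. So, for almost every $E\in I$, with probability at least $p_*$ we have $\im G^y(x,x;E+i0)>0$ for some $y\sim x$.

Let $\mathcal A$ be the essential support of the absolutely continuous spectrum of $H$, a random set defined up to Lebesgue-null sets. By (A2), deleting a vertex does not change it. The graph is infinite, since $\|A\|<K$. By ergodicity the measure of $\mathcal A$ in each rational interval is almost surely constant, so $\mathcal A$ is non-random. By the previous paragraph it contains almost all of $I$. In particular $I$ lies in the spectrum.

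For $n=\operatorname{dist}(x,w)$ we have $\langle\delta_x,H^n\delta_w\rangle>0$, so (A3) applies to every pair of vertices. Consequently, almost surely, $\im G(x,x;E+i0)>0$ for almost every $E\in I$.

Let $\mathcal N$ be the set of $E\in I$ at which $\Sigma_x(E+i0)$ does not exist as a number with positive imaginary part. It is almost surely Lebesgue-null, and it does not depend on $V_x$. By (A4), the spectral measure of $\delta_x$ almost surely gives it no mass. On $I\setminus\mathcal N$ the limit $G(x,x;E+i0)$ is finite. By (A1), this spectral measure has no singular part in $I$. This holds for every $x$.
\end{proof}

\section{Localization}\label{sec:pp}

\subsection{Main estimate and overview of the proof}
Now $\GG$ has degrees at most $K$ and $t\le g/(K\log K)$, so that $KtL\le g+o(1)$. Choose $\delta\in(0,1)$ such that $\rho\le\rho_+$ within distance $2\delta$ of $I$ and
\[
\lambda_0:=4g(1+\delta)\rho_+<1.
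\]
We shall remove the layers $a>2$ by adding an absorbing potential of strength $t^2$. For this we need a class of matrices that is closed under such changes.

Fix $E$, $\eta$ and a vertex $o$. A random matrix $M$ indexed by a finite vertex set is \emph{admissible} if its off-diagonal part is that of $tA$, and each diagonal entry has one of the forms
\[
M_{ww}=V_w-E-iW_w\ \text{ with }W_w\ge\eta,\qquad\text{or}\qquad M_{ww}=-iW_w\ \text{ with }W_w\ge1.
\]
The choice of form and the numbers $W_w$ are non-random. In the second case we call $w$ a \emph{sink}. Define
\[
a(x)=\sup_M\E\frac{|R_x(o)|}{|i+\Sigma_x|},\qquad a^*(x)=\sup_M\E\Big[\frac{|R_x(o)|}{|i+\Sigma_x|}\ind{|\Sigma_x|>\delta}\Big],
\]
where the suprema are over admissible matrices whose index set contains $x$ and $o$.

Given $M$ and $x$, let $\widehat M$ be obtained by replacing $M_{xx}$ with $-i$, and let $\widehat G=\widehat M^{-1}$. Then $|\widehat G(x,o)|=|R_x(o)|/|i+\Sigma_x|$. Hence $a\le1/\eta$ and $a(o)\le1$. Write $Pf(x)=K^{-1}\sum_{y\sim x}f(y)$.

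\begin{Prop}\label{prop:pp}
We have
\begin{align}
a(x)&\le(\lambda_0+o(1))\,Pa(x)+C\,Pa^*(x),\qquad x\ne o,\label{eq:a}\\
a^*(x)&\le CKt\,\big(a(x)+Pa(x)\big),\qquad\text{for all }x.\label{eq:astar}
\end{align}
\end{Prop}

The first inequality is the truncation. The second says that large self-energies carry little weight, which is why only the density near $E$ matters.

\begin{proof}[Proof of Theorem \ref{thm:pp}]
Since $Kt\to0$, Proposition \ref{prop:pp} gives $a\le\delta_o+Qa$ with
\[
Q=(\lambda_0+o(1))P+CKt\,P^2.
\]
This kernel does not depend on $o$, has range two, and has row sums at most some $\lambda<1$. As $a$ is bounded, iteration gives $a(x)\le\sum_{k\ge0}Q^k(x,o)$.

For the restriction of $H-z$ to a finite set, \eqref{eq:one}, Lemma \ref{lem:int} and Jensen's inequality give $\E|G(x,o)|^s\le C_sa(x)^s$ for $s<1$. By strong resolvent convergence and Fatou's lemma, the same bound holds on $\GG$. There are at most $K^n$ vertices at distance $n$ from $x$, so H\"older's inequality yields
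\[
\sum_{o:\,\operatorname{dist}(x,o)=n}\E|G(x,o)|^s\le C_sK^{n(1-s)}\Big(\frac{\lambda^{n/2}}{1-\lambda}\Big)^s.
\]
Taking $s$ close to $1$ proves \eqref{eq:fm}. Finally, $\sum_w|G(x,w)|^2$ increases as $\eta\downarrow0$, and its moment of order $s/2$ stays bounded by \eqref{eq:fm}. So (A5) applies.
\end{proof}

\subsection{Truncation}
Write $\E_y$ for the expectation over $V_y$ alone, and use hats for the quantities attached to $\widehat M$. Sums over $y\sim x$ are restricted to the index set of $M$. By \eqref{eq:ward}, $|\widehat G(x,y)|^2\le\im\widehat G(y,y)$. Lemma \ref{lem:int} then gives
\begin{equation}\label{eq:key}
\E_y|\widehat G(x,y)|^2\le\frac C{|i+\widehat\Sigma_y|}\le C,\qquad y\sim x.
\end{equation}
If $y$ is a sink, this holds without the expectation, by \eqref{eq:one}. Note that \eqref{eq:key} is uniform in all other potentials. This is the reason that cycles cause no difficulty.

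\begin{proof}[Proof of \eqref{eq:a}]
Obtain $\widetilde M$ from $M$ by deleting $x$ and subtracting $it^2$ from the diagonal at each neighbor of $x$. It is admissible. Let $f=\widetilde G(\cdot,o)$, extended by $f(x)=0$. Then
\[
\widehat Mf=\delta_o+\sum_{y\sim x}f(y)\,(it^2\delta_y+t\delta_x).
\]
Apply $\widehat G$ and evaluate at $x$. Since $|\widehat G(x,x)|\le1$,
\begin{equation}\label{eq:trunc}
|\widehat G(x,o)|\le\sum_{y\sim x}\big(t+t^2|\widehat G(x,y)|\big)|\widetilde G(y,o)|.
\end{equation}
By \eqref{eq:one},
\[
|\widetilde G(y,o)|=\frac{|\widetilde R_y(o)|}{|i+\widetilde\Sigma_y|}\,\Theta_y,\qquad\Theta_y=\frac{|i+\widetilde\Sigma_y|}{|\widetilde M_{yy}-\widetilde\Sigma_y|},
\]
and the first factor does not depend on $V_y$. We have $\widetilde W_y\ge t^2$, and $\Theta_y\le1$ if $y$ is a sink. So Lemma \ref{lem:int} gives
\[
\E_y\Theta_y\le4(1+\delta)\rho_+L+C+CL\ind{|\widetilde\Sigma_y|>\delta},\qquad\E_y\Theta_y^2\le Ct^{-2}.
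\]
By \eqref{eq:key} and the Cauchy--Schwarz inequality, $t^2\E_y[|\widehat G(x,y)|\Theta_y]\le Ct$. Taking expectations in \eqref{eq:trunc}, we find
\[
a(x)\le t\sum_{y\sim x}\Big[\big(4(1+\delta)\rho_+L+C\big)a(y)+CL\,a^*(y)\Big].
\]
This implies \eqref{eq:a}.
\end{proof}

\begin{proof}[Proof of \eqref{eq:astar}]
The $(x,x)$ entry of $\widehat M\widehat G$ equals $1$, which gives $t\sum_{y\sim x}\widehat G(x,y)=\Sigma_x/(i+\Sigma_x)$. Hence
\[
\ind{|\Sigma_x|>\delta}\le Ct\sum_{y\sim x}|\widehat G(x,y)|.
\]
By the second identity in \eqref{eq:one},
\[
|\widehat G(x,y)|\,|\widehat G(x,o)|\le|\widehat G(x,y)|\,|\widehat G^y(x,o)|+|\widehat G(x,y)|^2|\widehat R_y(o)|.
\]
Neither $\widehat G^y$ nor $\widehat R_y$ depends on $V_y$. By \eqref{eq:key}, the $\E_y$-expectation of the right side is at most
\[
C|\widehat G^y(x,o)|+C\frac{|\widehat R_y(o)|}{|i+\widehat\Sigma_y|}.
\]
Both $M$ with $y$ deleted and $\widehat M$ are admissible. So the full expectation is at most $C(a(x)+a(y))$. Summing over $y$ proves \eqref{eq:astar}.
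\end{proof}

\appendix
\section{Spectral background}\label{sec:back}
Let $\mu_x$ be the spectral measure of $H$ at $\delta_x$. We use the following results; see \cite{AWbook} for a general account.
\begin{enumerate}[({A}1)]
\item A Herglotz function has finite boundary values almost everywhere. The absolutely continuous part of $\mu_x$ has density $\pi^{-1}\im G(x,x;E+i0)$. The singular part is carried by the set where this limit is infinite.
\item (Kato--Rosenblum) Two self-adjoint operators that differ by a finite rank operator have unitarily equivalent absolutely continuous parts.
\item (Jak\v si\'c--Last \cite{JL}) Let the potentials be independent with absolutely continuous laws. If the cyclic subspaces of $\delta_x$ and $\delta_w$ are almost surely not orthogonal, then the restrictions of $H$ to them are almost surely unitarily equivalent. In particular $\mu_x$ and $\mu_w$ are then equivalent measures.
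\item (Spectral averaging \cite{SW}) With the other potentials fixed, $\int\mu_x(B)\,dV_x$ equals the Lebesgue measure of $B$, for every Borel set $B$.
\item (Simon--Wolff \cite{SW}) Suppose that for every $x$ and almost every $E\in I$, almost surely $\lim_{\eta\downarrow0}\sum_w|G(x,w)|^2<\infty$. Then the spectrum in $I$ is almost surely pure point.
\end{enumerate}

\section{Some estimates}\label{sec:est}

\begin{Lem}\label{lem:int}
Let $V$ have density $\rho$. Let $E\in I$, $\im\sigma\ge0$ and $W>0$, and put $\zeta=E+iW+\sigma$ and $\Theta=|i+\sigma|/|V-\zeta|$. Then
\[
\E\im\frac1{V-\zeta}\le\frac C{|i+\sigma|},\qquad\E\Theta^s\le C_s\quad\text{for }0<s<1.
\]
If $W\ge t^2$, then $\E\Theta\le CL$ and $\E\Theta^2\le Ct^{-2}$. If moreover $|\sigma|\le\delta<1$ and $\rho\le\rho_+$ on $[E-2\delta,E+2\delta]$, then $\E\Theta\le4(1+\delta)\rho_+L+C$, with $C$ depending on $\delta$.
\end{Lem}

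\begin{proof}
By \eqref{eq:rho}, the first expectation is at most a constant times its value for the Cauchy law, which is $\im(-i-\zeta)^{-1}$. Since $|i+\sigma|\le(1+|E|)|i+\zeta|$, the first bound follows.

Next, $|\sigma|\le|\sigma+iW|\le|V-E|+|V-\zeta|$, so
\[
\Theta\le1+C\,\frac{1+|V|}{|V-\zeta|}.
\]
Integrating against \eqref{eq:rho}, separately over $|v-\re\zeta|\le1$ and its complement, gives the bounds on $\E\Theta^s$, $\E\Theta$ and $\E\Theta^2$. For the last claim, use $|i+\sigma|\le1+\delta$ and $\int_{-\delta}^\delta(v^2+t^4)^{-1/2}dv\le4L+C$.
\end{proof}

The next bound is the fractional moment estimate of \cite{AM}.

\begin{Lem}\label{lem:AM}
Let $s\in(0,1)$ and $C_s=\sup_{\zeta\in\mathbb C}\E|V-\zeta|^{-s}$. Suppose that $q:=C_st^s\|A\|\le1/2$. If $w$ and $w'$ are at distance at least $n$ in $\GG\setminus B$, then $\E|G^B(w,w')|^s\le2C_sq^n$.
\end{Lem}

\begin{proof}
On a finite subgraph, averaging over $V_w$ in \eqref{eq:one} gives $\E|G^B(w,w)|^s\le C_s$ and
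\[
\E|G^B(w,w')|^s\le C_st^s\sum_{y\sim w}\E|G^{B\cup\{w\}}(y,w')|^s,\qquad w\ne w'.
\]
Iteration produces a sum over self-avoiding walks from $w$ to $w'$ outside $B$, where a walk of length $k$ has weight $C_s(C_st^s)^k$. There are at most $\|A\|^k$ such walks, and none if $k<n$. Fatou's lemma extends the bound to $\GG$.
\end{proof}

The last lemma is the spectral bound for factors of i.i.d.\ variables; see \cite{LN,BSV}. It takes the place of the independence of branches on a tree.

\begin{Lem}\label{lem:fiid}
Let $\GG$ be unimodular and transitive. Let $f_x=f(x,V)$ be real, bounded and equivariant under automorphisms. Then $\Var\big(\sum_{y\sim x}f_y\big)\le\|A\|^2\Var f_x$.
\end{Lem}

\begin{proof}
Replacing $f_x$ by its conditional expectation given the potentials in a large ball around $x$, and passing to the limit in $L^2$, we may assume that the covariance kernel $\mathsf C$ has finite range. It is then a bounded positive operator commuting with the automorphisms.

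For bounded operators $T,T'$ commuting with the automorphisms, mass transport gives $(TT')(x,x)=(T'T)(x,x)$. With $T=(\|A\|^2-A^2)^{1/2}$,
\[
0\le(T\mathsf CT)(x,x)=\|A\|^2\mathsf C(x,x)-(A\mathsf CA)(x,x).
\]
The last term is the variance of the sum.
\end{proof}

\end{document}
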